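\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Semistability and generators of small height]
{Semistable configurations and generators \\ of small height in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

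\begin{abstract}
We count the generators of a number field whose height is a small power of the discriminant. A field of degree $d$ and discriminant $D$ has $O_d(D^{20\theta^2})$ generators of relative height at most $D^{\theta}$, and this exponent is optimal up to an absolute factor. We then determine the order of magnitude of Ellenberg's exponent $f(\ell,d)$ for all $\ell$ and $d\ge3$, and prove that it exceeds the Ellenberg--Venkatesh value $1/(2\ell(d-1))$ if and only if $d>4\ell$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with the number of generators of small height of a number field, and with an exponent which Ellenberg attached to this number. We follow the principle, familiar from \cite{Bo} and \cite{Zh}, that semistability forces an inequality between heights. The semistable objects here are configurations of cotangent vectors, and their semistability comes from Galois symmetry.

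\medskip
We begin with the counting problem. Let $K$ be a number field of degree $d\ge2$, $D$ the absolute value of its discriminant, and $H_K$ the multiplicative Weil height relative to $K$. We set
\[
N'_K(X)=\#\{\alpha\in K\mid \QQ(\alpha)=K,\ H_K(\alpha)\le X\}.
\]
Silverman \cite{Si} proved that $N'_K(X)=0$ unless $X\gg_d D^{1/(2d-2)}$. At the other end, the asymptotic formulae of Schanuel \cite{Sc} and Widmer \cite{WiPr} describe $N'_K(X)$ when $X$ is large in terms of $K$. Between these ranges one has Schmidt's uniform estimate $N'_K(X)\ll_d X^2$ \cite{Sm}, and estimates on average over $K$ such as those of Frei and Widmer \cite{FW}. Our first result says that, for each individual field, the exponent $2$ can be replaced by a quantity which tends to zero with $\log X/\log D$.

\begin{IntroTheorem}[cf. Theorem~\ref{thm:upper} and Corollary~\ref{cor:sharp}]
\label{thm:A}
For every number field $K$ of degree $d\ge2$ and every $\theta\ge0$,
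\[
N'_K(D^{\theta})\ll_d D^{20\theta^2}.
\]
Conversely, if $d\ge3$ and $1/(d-1)\le\theta\le1/2$, then there are fields of degree $d$ with arbitrarily large $D$ for which $N'_K(D^{\theta})\gg_d D^{(1-1/d)\theta^2}$.
\end{IntroTheorem}

No hypothesis is made on the Galois group or on the subfields of $K$. Behind the estimate lies a geometric statement. Inside the $d$-dimensional affine space whose rational points are the elements of $K$, the generators in question lie on boundedly many subvarieties of bounded degree and of dimension at most about $10\theta d$ (cf. Proposition~\ref{prop:cover}).

Two points have to be settled in order to prove this. The first is how to use ramification for many elements at once. We distribute $\log D$ among the pairs of embeddings of $K$. Silverman's argument bounds the share of each pair separately. By a variant of the determinant method of \cite{BP} and \cite{HB}, we bound instead the total share of all pairs in a set $I$ of embeddings, provided that the coordinates indexed by $I$ satisfy no multilinear relation (cf. Proposition~\ref{prop:det}).

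The second is how to find such a set $I$ with a large share. On a subvariety defined over $\QQ$, the differentials of the $d$ coordinates form a semistable configuration. After balancing it, we draw a basis at random, and the expected share turns out to be large enough (cf. Proposition~\ref{prop:basis}).

\medskip
We now turn to Ellenberg's exponent. For a positive integer $\ell$, put
\[
M_{K,\ell}=\inf_{X\ge1}X^{-1/\ell}\bigl(1+N'_K(X)\bigr),
\qquad
f(\ell,d)=\liminf_{\substack{[K:\QQ]=d\\ D\to\infty}}\frac{-\log M_{K,\ell}}{\log D}.
\]
These quantities were introduced in \cite{El}, where the $\ell$-torsion of the class group is bounded under GRH by $O(D^{1/2+\varepsilon}M_{K,\ell})$. Silverman's inequality gives $f(\ell,d)\ge1/(2\ell(d-1))$, which is the saving obtained by Ellenberg and Venkatesh \cite{EV}. Ellenberg's problem is to find the size of $f(\ell,d)$, and in particular to decide whether it is larger than this. Widmer \cite{WiEl} recently computed $f(\ell,d)$ for $\ell\ge d/2$. As far as we know, no improvement of the lower bound was available for any pair $(\ell,d)$. The following theorem covers all pairs with $d\ge3$.

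\begin{IntroTheorem}[cf. Theorem~\ref{thm:f}]
\label{thm:B}
Let $d\ge3$ and $\ell\ge1$.
\begin{enumerate}
\item If $d\le4\ell$, then $f(\ell,d)=\dfrac1{2\ell(d-1)}$.
\item If $d>4\ell$, then $f(\ell,d)>\dfrac1{2\ell(d-1)}$ and $\dfrac1{80\ell^2}\le f(\ell,d)\le\dfrac1{4\ell^2}$.
\end{enumerate}
\end{IntroTheorem}

Thus $f(\ell,d)$ has the order of $1/(\ell\min\{\ell,d\})$, and it does not tend to zero as $d$ grows. We do not determine its exact value when $d>4\ell$.

Theorem~\ref{thm:A} is proved in \S\S1--3, apart from the examples. To locate the threshold $d=4\ell$ we need a sharper count just above Silverman's bound, which is given in \S4. The examples and the proof of Theorem~\ref{thm:B} are in \S5. Implied constants depend only on $d$, and on $\varepsilon$ or $n$ where these occur.

\section{Conjugates and the discriminant}

\subsection{Notation for heights}
Let $\sigma_1,\dots,\sigma_d$ be the embeddings of $K$ into $\CC$, and $L$ the field generated by their images. For $\alpha\in K$ we write $\alpha_i=\sigma_i(\alpha)$. For a place $w$ of $L$, let $|\cdot|_w$ extend a standard absolute value of $\QQ$, and put $n_w=[L_w:\QQ_w]/[L:\QQ]$. Let $\|\cdot\|_w$ be the maximum norm if $w$ is finite, and the Euclidean norm otherwise. The chordal distance on $\PP^1(L_w)$ is
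\[
[x,y]_w=\frac{|x_0y_1-x_1y_0|_w}{\|x\|_w\|y\|_w}\le1 .
\]
For $x\in L$ we set $h_2(x)=\sum_wn_w\log\|(x,1)\|_w$. This is invariant under conjugation, so $h_2(\alpha)$ makes sense for $\alpha\in K$. If $H_K(\alpha)\le X$, then
\begin{equation}\label{eq:eta}
h_2(\alpha)\le\eta,\qquad\text{where}\quad \eta=\frac1d\log X+\frac12\log2 .
\end{equation}
For distinct $x,y\in L$, the product formula gives
\begin{equation}\label{eq:liouville}
-\sum_wn_w\log[x,y]_w=h_2(x)+h_2(y).
\end{equation}

\subsection{The ramification matrix}
For each prime $\mathfrak p$ of $K$, lying over $p$, we fix $t_{\mathfrak p}$ with $O_{K_{\mathfrak p}}=\ZZ_p[t_{\mathfrak p}]$ (cf. \cite[III, \S6]{Se}). Let $w$ be a place of $L$ over $p$. Through $\sigma_i$, it induces a prime $\mathfrak p(i)$ of $K$, and $\sigma_i$ extends to an embedding $K_{\mathfrak p(i)}\to L_w$. Every $\QQ_p$-embedding of every $K_{\mathfrak p}$ with $\mathfrak p\mid p$ arises exactly once in this way. Let $t_i\in L_w$ be the image of $t_{\mathfrak p(i)}$, and define
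\[
\delta_w(i,j)=
\begin{cases}
-\log|t_i-t_j|_w&\text{if $i\ne j$ and $\mathfrak p(i)=\mathfrak p(j)$},\\
0&\text{otherwise}.
\end{cases}
\]
These numbers are non-negative. Since the $p$-part of $D$ is the product of the local discriminants,
\begin{equation}\label{eq:localdisc}
\sum_{i,j}\delta_w(i,j)=-\log|D|_p .
\end{equation}
We set $r_{ij}=\sum_{w\nmid\infty}n_w\delta_w(i,j)$. Then $r_{ij}=r_{ji}\ge0$, $r_{ii}=0$, and
\begin{equation}\label{eq:total}
\sum_{i,j}r_{ij}=\log D .
\end{equation}

Given $\alpha\in K$ and $\mathfrak p\mid p$, we can write $(\alpha:1)=(u(t_{\mathfrak p}):v(t_{\mathfrak p}))$ with $u,v\in\ZZ_p[T]$ such that $u(t_{\mathfrak p})$ or $v(t_{\mathfrak p})$ is a unit. We call $(u,v)$ a \emph{presentation} of $\alpha$ at $\mathfrak p$.

\begin{Lemma}\label{lem:pair}
\begin{enumerate}
\item For $\alpha\in K$ and a finite place $w$, we have $[\alpha_i,\alpha_j]_w\le e^{-\delta_w(i,j)}$.
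\item If $\QQ(\alpha)=K$, then $r_{ij}\le2h_2(\alpha)$ for all $i,j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We may assume that $i\neq j$ and $\mathfrak p(i)=\mathfrak p(j)$. For a presentation $(u,v)$ at this prime,
\[
[\alpha_i,\alpha_j]_w=|u(t_i)v(t_j)-v(t_i)u(t_j)|_w\le|t_i-t_j|_w .
\]

(2) For $i\ne j$ we have $\alpha_i\ne\alpha_j$, so this follows from (1) and \eqref{eq:liouville}.
\end{proof}

Summing (2) over all pairs, we recover Silverman's inequality:
\begin{equation}\label{eq:silverman}
H_K(\alpha)\ge2^{-d/2}D^{1/(2d-2)}\qquad\text{if }\QQ(\alpha)=K .
\end{equation}

\subsection{A determinant inequality}
For $I\subseteq\{1,\dots,d\}$ we write $r(I)=\sum_{i,j\in I}r_{ij}$.

\begin{Proposition}\label{prop:det}
Let $\mathcal A$ be a subset of $K$ on which $h_2\le\eta$, where $\eta\ge0$, and let $I$ satisfy $r(I)>8\eta\,\#I$. Then there is a non-zero polynomial $F_I\in L[x_i\mid i\in I]$, of degree at most one in each variable, which vanishes at $(\alpha_i)_{i\in I}$ for all $\alpha\in\mathcal A$.
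\end{Proposition}

\begin{proof}
Put $k=\#I$ and $N=2^k$. Note that $k\ge2$. If there is no such polynomial, we can find $\alpha^{(1)},\dots,\alpha^{(N)}\in\mathcal A$ such that the matrix with rows
\[
\bigotimes_{i\in I}\bigl(\alpha^{(s)}_i,1\bigr)\in L^N\qquad(s=1,\dots,N)
\]
has determinant $\Delta\ne0$. We set
\[
\Delta_w=|\Delta|_w\prod_{s=1}^N\prod_{i\in I}\bigl\|(\alpha^{(s)}_i,1)\bigr\|_w^{-1}.
\]
If $w$ is infinite, then $\Delta_w\le1$ by Hadamard's inequality.

\begin{Claim}
If $w$ is finite, then $\log\Delta_w\le-\frac N8\sum_{i,j\in I}\delta_w(i,j)$.
\end{Claim}

\begin{proof}
Choose a presentation $(u_{s,\mathfrak p},v_{s,\mathfrak p})$ of $\alpha^{(s)}$ at each $\mathfrak p$ over the residue characteristic $p$ of $w$. Let $\Phi\in\ZZ_p[T_i\mid i\in I]$ be the determinant of the matrix with rows
\[
\bigotimes_{i\in I}\bigl(u_{s,\mathfrak p(i)}(T_i),\,v_{s,\mathfrak p(i)}(T_i)\bigr).
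\]
Since $\Delta_w$ does not change when the homogeneous coordinates are rescaled, $\Delta_w=|\Phi((t_i)_{i\in I})|_w$.

Let $i<j$ be elements of $I$ with $\mathfrak p(i)=\mathfrak p(j)$. There are $N/4$ columns which select $u$ in the factor $i$ and $v$ in the factor $j$. From each of them, subtract the column in which these two selections are exchanged and the others are kept. All entries of the new column are divisible by $T_i-T_j$. Hence $(T_i-T_j)^{N/4}$ divides $\Phi$.

The polynomials $T_i-T_j$ $(i<j)$ are pairwise non-associated primes of a unique factorization domain. Thus the product of these powers divides $\Phi$, and we get the claim by substituting $T_i=t_i$.
\end{proof}

By the product formula and the claim,
\[
\frac N8\,r(I)\le-\sum_wn_w\log\Delta_w=\sum_{s=1}^Nk\,h_2(\alpha^{(s)})\le Nk\eta,
\]
which contradicts our assumption.
\end{proof}

\begin{Remark}
The exponent $N/4$ for each pair also reflects the grading on the fusion product, in the sense of Feigin and Loktev \cite{FL}, of two-dimensional representations of $\mathfrak{sl}_2$. We do not need this interpretation.
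\end{Remark}

\section{Semistable configurations of vectors}

\subsection{Symmetry and semistability}
Let $v_1,\dots,v_d$ be vectors which span $\CC^k$, where $k\ge1$. For $J\subseteq\{1,\dots,d\}$, let $\rk(J)$ be the dimension of the span of $\{v_j\}_{j\in J}$. We call $I$ a \emph{basis} if $\#I=\rk(I)=k$. The configuration is \emph{semistable} if
\[
\rk(J)\ge\frac kd\,\#J\qquad\text{for all }J.
\]

\begin{Lemma}\label{lem:semistable}
If the function $\rk$ is invariant under a transitive group of permutations of $\{1,\dots,d\}$, then the configuration is semistable.
\end{Lemma}

\begin{proof}
The function $e(J)=(k/d)\#J-\rk(J)$ satisfies
\[
e(J\cup J')+e(J\cap J')\ge e(J)+e(J').
\]
Hence the sets on which $e$ is maximal are closed under unions. The largest of them is invariant, so it is either empty or the whole set. In both cases the maximum is $0$.
\end{proof}

\subsection{Bases of large weight}
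The next proof combines two known devices. One is the balancing of a semistable configuration, due to Kempf and Ness \cite{KN}, Barthe \cite{Ba} and Forster \cite{Fo}. The other is the determinantal measure on bases (cf. \cite{Ly}). We include what is needed of both.

\begin{Proposition}\label{prop:basis}
Let $v_1,\dots,v_d$ be a semistable configuration spanning $\CC^k$. Let $(r_{ij})$ be a real matrix with $r_{ii}=0$ and $0\le r_{ij}\le b$. Then there is a basis $I$ with
\[
\sum_{i,j\in I}r_{ij}\ge\frac{k^2}{d^2}\sum_{i,j}r_{ij}-bk .
\]
\end{Proposition}

\begin{proof}
Put $\kappa=k/d$. For $s\in\RR^d$, let $A$ be the $k\times d$ matrix with columns $e^{s_i/2}v_i$. We set
\[
B=(AA^*)^{-1/2}A,\qquad Q=B^*B,\qquad \pi(I)=|\det B_I|^2\quad(\#I=k),
\]
where $B_I$ consists of the columns indexed by $I$. Then $Q$ is an orthogonal projection of rank $k$, so $\sum_{i,j}|Q_{ij}|^2=k$. For $Z=\operatorname{diag}(z_1,\dots,z_d)$, the Cauchy--Binet formula gives
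\[
\sum_I\pi(I)\prod_{i\in I}(1+z_i)=\det\bigl(B(1+Z)B^*\bigr)=\det(1+ZQ).
\]
Thus $\pi$ is a probability measure on the bases, and for $i\neq j$,
\[
\sum_{I\ni i}\pi(I)=Q_{ii},\qquad
\sum_{I\ni i,j}\pi(I)=Q_{ii}Q_{jj}-|Q_{ij}|^2 .
\]
Taking the expectation of $\sum_{i,j\in I}r_{ij}$, we obtain
\begin{equation}\label{eq:expect}
\max_{I\text{ a basis}}\ \sum_{i,j\in I}r_{ij}\ge\sum_{i,j}r_{ij}Q_{ii}Q_{jj}-bk .
\end{equation}

It remains to choose $s$ so that all $Q_{ii}$ are arbitrarily close to $\kappa$. Consider
\[
\Lambda(s)=\log\Bigl(\sum_I|\det(v_i)_{i\in I}|^2\,e^{\sum_{i\in I}s_i}\Bigr)-\kappa\sum_is_i .
\]
Its partial derivatives are $\partial_i\Lambda=Q_{ii}-\kappa$.

Let us check that $\Lambda$ is bounded below. Given $s$, renumber so that $s_1\ge\dots\ge s_d$, and let $I$ be the set of those $m$ with $\rk\{1,\dots,m\}>\rk\{1,\dots,m-1\}$. This is a basis. By partial summation and semistability,
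\[
\sum_{i\in I}s_i-\kappa\sum_is_i=\sum_{m=1}^{d-1}(s_m-s_{m+1})\bigl(\rk\{1,\dots,m\}-\kappa m\bigr)\ge0 .
\]
So $\Lambda(s)$ is at least the minimum of $\log|\det(v_i)_{i\in I}|^2$ over all bases.

For $\tau>0$, let $s$ minimize $\Lambda(s)+\tau|s|^2$. Then $\tau|s|^2\le\Lambda(0)-\inf\Lambda$, and therefore $|\nabla\Lambda(s)|=2\tau|s|\to0$ as $\tau\to0$. Passing to the limit in \eqref{eq:expect} finishes the proof.
\end{proof}

\section{The proof of the upper bound}

\subsection{Subvarieties containing the small generators}
We fix a $\ZZ$-basis of $O_K$, and use it to identify $K$ with the set of rational points of $Y=\mathbb A^d_{\QQ}$. The embeddings $\sigma_i$ give linear coordinates $x_1,\dots,x_d$ on $Y_{\overline\QQ}$ with $x_i(\alpha)=\alpha_i$. The group $\Gal(\overline\QQ/\QQ)$ permutes these coordinates transitively.

Let $X\ge1$, let $\eta$ be as in \eqref{eq:eta}, and let $\mathcal A$ be the set counted by $N'_K(X)$.

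\begin{Proposition}\label{prop:cover}
The set $\mathcal A$ is covered by $O(1)$ geometrically irreducible subvarieties $W\subseteq Y$, defined over $\QQ$, with $\deg W\ll1$ and
\[
\dim W\le\frac{10d^2\eta}{\log D}.
\]
\end{Proposition}

\begin{proof}
We may assume that $\mathcal A\ne\emptyset$. Then $r_{ij}\le2\eta$ by Lemma~\ref{lem:pair}. For each $I$ with $r(I)>8\eta\,\#I$, choose $F_I$ as in Proposition~\ref{prop:det}. Let $Z\subseteq Y_{\overline\QQ}$ be the common zero set of these polynomials. It contains $\mathcal A$.

\medskip
{\bf Step 1.} We first cover the rational points of $Z$ by varieties defined over $\QQ$. By B\'ezout's inequality (cf. \cite[Example~12.3.1]{Fu}), $Z$ has $O(1)$ irreducible components, each of degree $O(1)$. If a component $W$ differs from one of its Galois conjugates $W'$, replace it by the components of $W\cap W'$. This loses no rational point, lowers the dimension, and keeps the number and the degrees of the varieties bounded. We repeat the operation on the new varieties. After at most $d+1$ rounds, $\mathcal A$ is covered by $O(1)$ irreducible Galois-stable subvarieties of $Z$, each of degree $O(1)$.

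\medskip
{\bf Step 2.} Let $W$ be one of them, and assume that $k=\dim W\ge1$. For $J\subseteq\{1,\dots,d\}$, let $\rk(J)$ be the transcendence degree over $\overline\QQ$ of the functions $x_j|_W$ $(j\in J)$. Since $W$ is Galois-stable, $\rk$ is invariant under a transitive permutation group. Since the characteristic is zero, $\rk$ is also the rank function of the configuration $dx_1,\dots,dx_d$ in the cotangent space of $W(\CC)$ at a general point. By Lemma~\ref{lem:semistable}, this configuration is semistable.

Now Proposition~\ref{prop:basis} and \eqref{eq:total} give a basis $I$ with
\[
r(I)\ge\frac{k^2}{d^2}\log D-2\eta k .
\]
The functions $x_i|_W$ $(i\in I)$ are algebraically independent, and $W\subseteq Z$. So $I$ is not one of the sets for which $F_I$ was chosen; that is, $r(I)\le8\eta k$. The two inequalities give $k\le10d^2\eta/\log D$.
\end{proof}

\subsection{Counting points on a subvariety}

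\begin{Lemma}\label{lem:count}
Let $W\subseteq Y$ be a geometrically irreducible subvariety of dimension $k$, defined over $\QQ$. Then $\#(\mathcal A\cap W)\ll(\deg W)\,X^{2k/d}$.
\end{Lemma}

\begin{proof}
By Bertrand's postulate there is a prime $p>\max\{d,e^{2\eta}\}$ with $p\ll X^{2/d}$. For $c\in\{0,\dots,d\}$ put $\iota_c(\alpha)=(\alpha-c)^{-1}$.

Let $\alpha\in\mathcal A$. Each of the at most $d$ primes of $K$ over $p$ is a zero of $\alpha-c$ for at most one such $c$. Hence $\iota_c(\alpha)$ is integral over $p$ for some $c$. It suffices to count the set $\mathcal A_c$ of elements of $\mathcal A\cap W$ for which a given $c$ works.

Reduction of $\iota_c(\alpha)$ defines a map $\mathcal A_c\to O_K/pO_K=\mathbb F_p^d$, and this map is injective. Indeed, $\iota_c$ belongs to $\PGL_2(\ZZ)$, so it preserves chordal distances at finite places. If $\alpha\ne\beta$ had the same image, we would have $[\alpha_1,\beta_1]_w\le1/p$ for all $w\mid p$. Then \eqref{eq:liouville} would give $\log p\le2\eta$, which is false.

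Assume that $\mathcal A_c\neq\emptyset$. By Cramer's rule, $\iota_c$ is a birational self-map of $Y$ over $\QQ$, given by polynomials of degree at most $d$. So $\iota_c(\mathcal A_c)$ lies on a variety $W_c$ over $\QQ$ of dimension $k$ and degree $O(\deg W)$. The closure of $W_c$ in $\PP^d_{\ZZ}$ is flat over $\ZZ$. Its fiber over $p$ therefore has pure dimension $k$ and degree $\deg W_c$, and has $O((\deg W)p^k)$ points over $\mathbb F_p$. The image of $\mathcal A_c$ lies among these points.
\end{proof}

\subsection{The upper bound}

\begin{Theorem}\label{thm:upper}
For all $X\ge1$, we have $N'_K(X)\ll X^{20\log X/\log D}$.
\end{Theorem}

\begin{proof}
If $X>D$, apply Lemma~\ref{lem:count} to $W=Y$, which gives $N'_K(X)\ll X^2$. If $X\le D$, Proposition~\ref{prop:cover} and Lemma~\ref{lem:count} give
\[
N'_K(X)\ll X^{20d\eta/\log D}
=X^{20\log X/\log D}\cdot2^{10d\log X/\log D}.
\]
The last factor is at most $2^{10d}$.
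\end{proof}

\begin{Corollary}
The number of points $P\in\PP^n(K)$ with $\QQ(P)=K$ and $H_K(P)\le X$ is $O(X^{20n\log X/\log D})$.
\end{Corollary}

\begin{proof}
Let $z\in K^{n+1}$ represent $P$. Its conjugates $z_1,\dots,z_d$ are pairwise non-proportional. Hence
\[
\det(\lambda_0,\dots,\lambda_n)\prod_{m=1}^n\prod_{i<j}\bigl(\lambda_m(z_i)\lambda_0(z_j)-\lambda_m(z_j)\lambda_0(z_i)\bigr)
\]
is a non-zero polynomial of degree $O(1)$ in the coefficients of the linear forms $\lambda_0,\dots,\lambda_n$. It is non-zero for some choice of integer coefficients of size $O(1)$. For this choice, the numbers $\lambda_m(z)/\lambda_0(z)$ $(1\le m\le n)$ determine $P$, and each of them is a generator of $K$ of height $O(X)$.

Thus the number of points is $O(N'_K(CX)^n)$ for some $C\ll1$. We conclude by Theorem~\ref{thm:upper} if $X\le D$, and by $N'_K(CX)\ll X^2$ otherwise.
\end{proof}

\section{Generators of nearly minimal height}

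Throughout this section $d\ge4$, and we put $X_0=D^{1/(2d-2)}$ and $X_1=(D/d^d)^{1/(2d-4)}$. Our aim is to bound $N'_K(X)$ for $X<X_1$. We shall see that only one orbit of $\PGL_2(\QQ)$ contributes, and then estimate its contribution by a product of local integrals.

\subsection{Reduction to a single orbit}
The following lemma is an arithmetic form of the Castelnuovo--Severi inequality.

\begin{Lemma}\label{lem:orbit}
Any two generators of $K$ of height less than $X_1$ lie in the same orbit of $\PGL_2(\QQ)$.
\end{Lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be generators in different orbits. Then $1,\alpha,\beta,\alpha\beta$ are linearly independent over $\QQ$. Let $V_m$ be the span of the monomials $\alpha^i\beta^j$ with $0\le i\le m$ and $0\le j\le1$. As $\alpha$ generates $K$, the space $V_{m+1}=V_m+\alpha V_m$ is larger than $V_m$ unless $V_m=K$. Since $\dim V_1=4$, we get $V_{d-3}=K$.

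Choose a basis of $K$ among the monomials spanning $V_{d-3}$. It lies in the fractional ideal $\mathfrak a=(1,\alpha)^{d-3}(1,\beta)$. So the determinant of its conjugates has absolute value at least $N(\mathfrak a)D^{1/2}$. Comparing with Hadamard's inequality, we find
\[
D^{1/2}\le d^{d/2}H_K(\alpha)^{d-3}H_K(\beta).
\]
Hence one of the two heights is at least $X_1$.
\end{proof}

\subsection{Local integrals}
We fix a generator $\alpha$ of $K$. For each place $v$ of $\QQ$, choose a place of $L$ over $v$, and denote its chordal distance by $[\ ,\ ]_v$. For $g\in\PGL_2(\QQ_v)$ we set
\[
\phi_v(g)=\prod_{i\ne j}[g\alpha_i,g\alpha_j]_v .
\]
This function is left invariant under $U_v$, where $U_p=\PGL_2(\ZZ_p)$ and $U_\infty=\operatorname{PO}(2)$. We use the Haar measure giving volume $1$ to $U_p$, and a fixed Haar measure on $\PGL_2(\RR)$.

Every coset $U_pg$ contains a rational matrix. So Lemma~\ref{lem:pair} and \eqref{eq:localdisc} show that $\phi_p\le|D|_p$. Thus the functions
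\[
\psi_p=\phi_p/|D|_p,\qquad\psi_\infty=\phi_\infty
\]
are at most $1$. For $\gamma\in\PGL_2(\QQ)$, the value $\phi_v(\gamma)$ does not depend on the chosen place of $L$, and \eqref{eq:liouville} yields
\begin{equation}\label{eq:product}
\prod_v\psi_v(\gamma)=D\exp\bigl(-2d(d-1)h_2(\gamma\alpha)\bigr).
\end{equation}
Let $E$ be the absolute value of the discriminant of the primitive minimal polynomial of $\alpha$ over $\ZZ$. Gauss's lemma gives $\phi_p(1)=|E|_p$. We also put $m_v=\min_{i\ne j}[\alpha_i,\alpha_j]_v$, so that $m_v^2\ge\phi_v(1)$.

\begin{Lemma}\label{lem:local}
Let $0<\varepsilon\le1$ and $s=(2+\varepsilon)/(d(d-1))$.
\begin{enumerate}
\item $\displaystyle\int_{\PGL_2(\QQ_p)}\psi_p^s\,dg\le\bigl(1+2d\operatorname{ord}_pE\bigr)\bigl(1+O(p^{-1-\varepsilon/2})\bigr)$.
\item $\displaystyle\int_{\PGL_2(\RR)}\psi_\infty^s\,dg\ll1+\log(1/m_\infty)$.
\end{enumerate}
\end{Lemma}

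\begin{proof}
Write $g=u\operatorname{diag}(1,t)u'$ with $u,u'\in U_v$ and $r=|t|_v\le1$. Put $\xi=u'^{-1}(0:1)\in\PP^1(\QQ_v)$. The value $\phi_v(g)$ depends only on $(\xi,r)$, and we denote it by $\phi_v(\xi,r)$; likewise for $\psi_v$.

The matrix $g$ multiplies the norm of $(\alpha_i,1)$ by $\max\{r,[\alpha_i,\xi]_v\}$. This is exact if $v$ is finite, and holds up to a factor between $1$ and $\sqrt2$ otherwise. Hence
\begin{equation}\label{eq:cartan}
\phi_v(\xi,r)\asymp\phi_v(1)\,r^{d(d-1)}\prod_i\max\{r,[\alpha_i,\xi]_v\}^{-2(d-1)} .
\end{equation}
All but at most one of the $\alpha_i$ are at distance at least $m_v$ from $\xi$ (at least $m_v/2$ if $v=\infty$). Keeping only the pairs among $d-1$ such conjugates, we get
\begin{equation}\label{eq:decay}
\phi_v(\xi,r)\ll(r/m_v^2)^{(d-1)(d-2)} .
\end{equation}
For finite $v$, the implied constants in \eqref{eq:cartan} and \eqref{eq:decay} are $1$. Put $b=s(d-1)(d-2)$. Since $d\ge4$, we have $b\ge1+\varepsilon/2$ and $b\ge s$.

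\medskip
(1) The integral is a sum over the cosets $U_pg$. These are the vertices of a tree. Its root is $U_p$, and its vertices of level $n\ge1$ are the balls of radius $r=p^{-n}$ in $\PP^1(\QQ_p)$, with $\xi$ as a center.

Let $\mathcal H$ consist of the root and of the balls for which $[\alpha_i,\xi]_p<pr$ for some $i$. Two points of $\PP^1(\QQ_p)$ at distance less than $pr$ are at distance at most $r$. So $\mathcal H$ has at most $d$ vertices on each level.

Put $\nu=\operatorname{ord}_pE$. We have $m_p^{-2}\le p^\nu$ and $|D|_p^{-1}\le p^{\nu}$. By \eqref{eq:decay}, on level $n$ we have $\psi_p^s\le\min\{1,p^{-b(n-2\nu)}\}$. Therefore
\[
\sum_{\mathcal H}\psi_p^s\le1+2d\nu+O(p^{-b}).
\]

Now let $(\xi,r)$ be a vertex outside $\mathcal H$, whose nearest ancestor in $\mathcal H$ is $j\ge1$ levels higher. Then $[\alpha_i,\xi]_p\ge p^jr$ for all $i$, and \eqref{eq:cartan} gives
\[
\psi_p(\xi,r)^s=p^{-j(2+\varepsilon)}\psi_p(\xi,p^jr)^s .
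\]
A vertex has at most $2p^j$ descendants $j$ levels below it. So the full sum is at most $1+2\sum_{j\ge1}p^{-j(1+\varepsilon)}$ times the sum over $\mathcal H$. This proves (1).

\medskip
(2) In the coordinates $(\xi,r)$, the Haar measure is $\ll r^{-2}\,d\xi\,dr$, where $d\xi$ is arc length on $\PP^1(\RR)$. Put $\rho=\max\{r,\min_i[\alpha_i,\xi]_\infty\}$. By \eqref{eq:cartan},
\[
\psi_\infty(\xi,r)\ll(r/\rho)^{d(d-1)}\psi_\infty(\xi,\rho).
\]
Using \eqref{eq:decay} and $\psi_\infty\le1$, we obtain
\[
\psi_\infty(\xi,r)^s\ll(r/\rho)^2\min\{1,\rho/m_\infty^2\}
\le(r/\rho)^{3/2}\min\{1,r/m_\infty^2\}^{1/2}.
\]
The set of $\xi$ within distance $y$ of some $\alpha_i$ has length $O(y)$. Hence $\int(r/\rho)^{3/2}d\xi\ll r$, and the integral in (2) is
\[
\ll\int_0^1\min\{1,r/m_\infty^2\}^{1/2}\,\frac{dr}r=2+2\log(1/m_\infty).\qedhere
\]
\end{proof}

\subsection{The count in the orbit}

\begin{Proposition}\label{prop:near}
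For $1\le X<X_1$ and every $\varepsilon>0$,
\[
N'_K(X)\ll D^{\varepsilon}(X/X_0)^{4/d}.
\]
\end{Proposition}

\begin{proof}
We may assume that $\varepsilon\le1$ and that there is a generator $\alpha$ with $H_K(\alpha)\le X$. Let $s$ be as in Lemma~\ref{lem:local}, and put $\Psi=\prod_v\psi_v^s$, a function on the adelic group of $\PGL_2$. By Lemma~\ref{lem:orbit}, \eqref{eq:eta} and \eqref{eq:product},
\[
N'_K(X)\ll(X/X_0)^{(2d-2)s}\sum_{\gamma\in\PGL_2(\QQ)}\Psi(\gamma).
\]

Fix a compact neighborhood $\Omega$ of the identity in $\PGL_2(\RR)$ such that $\Omega^{-1}\Omega\cap\PGL_2(\ZZ)=\{1\}$. The sets $(\Omega\times\prod_pU_p)\gamma$ are pairwise disjoint and have the same volume, and $\Psi\gg\Psi(\gamma)$ on each of them. So the sum is bounded by a constant times the product of the local integrals. By Lemma~\ref{lem:local} and the divisor bound, it is
\[
\ll E^{\varepsilon}\bigl(1+\log(1/m_\infty)\bigr).
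\]

Finally, \eqref{eq:product} with $\gamma=1$ gives
\[
\phi_\infty(1)/E\gg X^{-(2d-2)}\ge D^{-3/2}.
\]
Thus $E\ll D^{3/2}$ and $m_\infty^2\gg D^{-3/2}$. Since $(2d-2)s=(4+2\varepsilon)/d$ and $X\le D$, the proposition follows after rescaling $\varepsilon$.
\end{proof}

\section{Ellenberg's exponent}

\subsection{Pure fields}
Let $d\ge3$. Take primes $d<p<q<2p$, and put $K=\QQ(\alpha)$ with $\alpha^d=p/q$. These are the classical examples in which \eqref{eq:silverman} is sharp (cf. \cite{Ru}). The primes $p$ and $q$ are totally and tamely ramified, and every other ramified prime divides $d$. Hence
\[
[K:\QQ]=d,\qquad H_K(\alpha)=q,\qquad D\asymp q^{2d-2}.
\]

\begin{Proposition}\label{prop:pure}
There is a constant $C$, depending only on $d$, such that for these fields, for every integer $k$ with $1\le k<d/2$ and every $X\ge Cq^k$,
\[
N'_K(X)\gg(X/q^k)^{(2k+2)/d}.
\]
\end{Proposition}

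\begin{proof}
Consider pairs $(A,B)$ of integer polynomials of degree at most $k$, whose $2k+2$ coefficients are coprime and at most $R$ in absolute value. There are $\gg R^{2k+2}$ of them.

We discard a pair if its resultant, as a pair of binary forms of degree $k$, is zero. We also discard it if $A(\alpha_i)B(\alpha_j)=A(\alpha_j)B(\alpha_i)$ for some $i\ne j$. Each condition is the vanishing of a non-zero polynomial of degree $O(1)$ in the coefficients; for the second, take $A=T$ and $B=1$. So only $O(R^{2k+1})$ pairs are discarded.

For a remaining pair, $A(\alpha)/B(\alpha)$ generates $K$ and has height at most $((k+1)R)^dq^k$. If two remaining pairs give the same number, then $AB'-A'B$ vanishes at $\alpha$ and has degree less than $d$. So it is zero, and $(A',B')=\pm(A,B)$. It remains to take $R=(X/q^k)^{1/d}/(k+1)$.
\end{proof}

\begin{Corollary}\label{cor:sharp}
Let $1/(d-1)\le\theta\le1/2$. If $q$ is large, then $N'_K(D^\theta)\gg D^{(1-1/d)\theta^2}$.
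\end{Corollary}

\begin{proof}
Take $k=\lfloor\theta(d-1)\rfloor$. Then $1\le k<d/2$ and $D^\theta/q^k\gg D^{\theta/2}$. Moreover, $(2k+2)/d\ge2\theta(1-1/d)$.
\end{proof}

\subsection{The size of the exponent}

\begin{Theorem}\label{thm:f}
Let $d\ge3$ and $\ell\ge1$. If $d\le4\ell$, then $f(\ell,d)=1/(2\ell(d-1))$. If $d>4\ell$, then
\[
\max\left\{\frac1{80\ell^2},\ \frac1{2\ell(d-1)}+\frac{d-4\ell}{2\ell d(d-1)(d-2)}\right\}
\le f(\ell,d)\le\frac1{4\ell^2}.
\]
\end{Theorem}

\begin{proof}
We start with the lower bounds, which come from three choices of $X$ in the definition of $M_{K,\ell}$.

For $X$ just below $2^{-d/2}D^{1/(2d-2)}$, the inequality \eqref{eq:silverman} gives $f(\ell,d)\ge1/(2\ell(d-1))$.

For $X=D^{1/(40\ell)}$, Theorem~\ref{thm:upper} gives
\[
M_{K,\ell}\ll D^{-1/(40\ell^2)+1/(80\ell^2)},
\]
and hence $f(\ell,d)\ge1/(80\ell^2)$.

If $d>4\ell$, we take $X=X_1/2$. For large $D$ we have $X\ge X_0$, and Proposition~\ref{prop:near} gives
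\[
M_{K,\ell}\ll D^\varepsilon X_0^{-1/\ell}(X/X_0)^{4/d-1/\ell}.
\]
Since $X/X_0\asymp D^{1/(2(d-1)(d-2))}$, this is the remaining lower bound.

\medskip
For the upper bounds, let $k$ be an integer with $1\le k<d/2$ and $(2k+2)/d\ge1/\ell$. For the fields of Proposition~\ref{prop:pure},
\[
X^{-1/\ell}\bigl(1+N'_K(X)\bigr)\gg q^{-k/\ell}\qquad\text{for all }X\ge1.
\]
Indeed, this is trivial for $X<Cq^k$, and follows from that proposition otherwise. Letting $q\to\infty$, we get
\[
f(\ell,d)\le\frac k{2\ell(d-1)}.
\]
If $d\le4\ell$, we may take $k=1$. If $d>4\ell$, we take $k=\lceil d/(2\ell)\rceil-1$. Then $2\ell k\le d-1$, so that $f(\ell,d)\le1/(4\ell^2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. 134 (1998), 335--361.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

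\bibitem{Bo} J.-B. Bost, \emph{Semi-stability and heights of cycles}, Invent. Math. 118 (1994), 223--253.

\bibitem{El} J. S. Ellenberg, \emph{Points of low height on $\PP^1$ over number fields and bounds for torsion in class groups}, Computational arithmetic geometry, Contemp. Math. 463 (2008), 45--48.

\bibitem{EV} J. S. Ellenberg and A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007), Art. ID rnm002.

\bibitem{FL} B. Feigin and S. Loktev, \emph{On generalized Kostka polynomials and the quantum Verlinde rule}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999), 61--79.

\bibitem{Fo} J. Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002), 612--625.

\bibitem{FW} C. Frei and M. Widmer, \emph{Averages and higher moments for the $\ell$-torsion in class groups}, Math. Ann. 379 (2021), 1205--1229.

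\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002), 553--595.

\bibitem{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732 (1979), 233--243.

\bibitem{Ly} R. Lyons, \emph{Determinantal probability measures}, Publ. Math. IH\'ES 98 (2003), 167--212.

\bibitem{Ru} W. M. Ruppert, \emph{Small generators of number fields}, Manuscripta Math. 96 (1998), 17--22.

\bibitem{Sc} S. H. Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France 107 (1979), 433--449.

\bibitem{Sm} W. M. Schmidt, \emph{Northcott's theorem on heights I. A general estimate}, Monatsh. Math. 115 (1993), 169--181.

\bibitem{Se} J.-P. Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\bibitem{Si} J. H. Silverman, \emph{Lower bounds for height functions}, Duke Math. J. 51 (1984), 395--403.

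\bibitem{WiPr} M. Widmer, \emph{Counting primitive points of bounded height}, Trans. Amer. Math. Soc. 362 (2010), 4793--4829.

\bibitem{WiEl} M. Widmer, \emph{A short remark on the $\ell$-torsion part of class groups}, arXiv:2603.08121 (2026).

\bibitem{Zh} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996), 77--105.

\end{thebibliography}

\end{document}
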